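\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\GL{\operatorname{GL}}
\def\Fr{\operatorname{Fr}}
\def\li{\operatorname{li}}
\def\ord{\operatorname{ord}}
\def\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On Titchmarsh Divisor Problems for Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

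\begin{abstract}
Let $E/\Q$ be a non-CM elliptic curve and let $d_1(p)$ be the first invariant factor of $E(\F_p)$. Kowalski conjectured that $\sum_{p\le x}d_1(p)$ is asymptotic to a constant times $x/\log x$. Assuming GRH, we show that this sum is $O(x(\log\log x)^2/\log x)$, where earlier methods give $O(x^{7/6+\varepsilon})$. We also show that the conjectured asymptotic holds once an explicit thin set of primes is removed. Without any hypothesis, we bound the sum by $O(x\log x)$ and determine all moments of $d_1(p)$ of order less than $1$. We also prove the divisor conjectures of Akbary--Ghioca and Freiberg--Kurlberg for $E$, which were known only under GRH. The main tool is a Brun--Titchmarsh inequality for division fields, proved by Pad\'e approximation.
\end{abstract}

\maketitle

\section{Introduction}

The Titchmarsh divisor problem asks how many divisors $p-1$ has on average as $p$ runs over the primes. The answer is
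\[
\sum_{p\le x}\tau(p-1)\sim\frac{\zeta(2)\zeta(3)}{\zeta(6)}\,x.
\]
Titchmarsh \cite{Titchmarsh} proved this under the Generalized Riemann Hypothesis (GRH), and Linnik \cite{Linnik} removed the hypothesis. The sum counts pairs $(p,d)$ for which $\F_p$ contains $d$ distinct $d$-th roots of unity, so it has counterparts for other algebraic groups. For an elliptic curve $E/\Q$ and a prime $p$ of good reduction, write
\[
E(\F_p)\simeq\Z/d_1(p)\Z\times\Z/d_2(p)\Z,\qquad d_1(p)\mid d_2(p).
\]
Then $d$ divides $d_1(p)$ exactly when $E(\F_p)$ contains $d^2$ points killed by $d$. Kowalski \cite[Section 3.1]{Kowalski} raised the following question, which he called the elliptic splitting problem.

\begin{question}
Given an elliptic curve $E/\Q$, how does $\sum_{p\le x}d_1(p)$ grow as $x\to\infty$?
\end{question}

The link with the classical problem is provided by the division fields of $E$. Put
\[
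n_d\coloneqq[\Q(E[d]):\Q]\qquad\text{and}\qquad\pi_E(x;d)\coloneqq\#\{p\le x: d\mid d_1(p)\}.
\]
The primes counted by $\pi_E(x;d)$ split completely in $\Q(E[d])$, and they have density $1/n_d$. If $f$ is an arithmetic function and $g$ is defined by $f(k)=\sum_{d\mid k}g(d)$, then
\begin{equation}\label{E:Expand}
\sum_{p\le x}f(d_1(p))=\sum_{d\ge1}g(d)\,\pi_E(x;d).
\end{equation}
One therefore expects the average of $f(d_1(p))$ to be
\begin{equation}\label{E:Const}
C_E(f)\coloneqq\sum_{d\ge1}\frac{g(d)}{n_d}.
\end{equation}
For $f(k)=k$, the function $g$ is Euler's function $\varphi$, and the prediction reads as follows.

\begin{conjecture}[Kowalski, {\cite[Section 3.2]{Kowalski}}; see {\cite[Conjecture 1]{Bell}}]\label{C:Kowalski}
If $E/\Q$ does not have complex multiplication (CM), then
\[
\sum_{p\le x}d_1(p)\sim C_E\li(x),\qquad\text{where}\quad C_E\coloneqq\sum_{d\ge1}\frac{\varphi(d)}{n_d}.
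\]
\end{conjecture}

Slowly growing functions $f$ are well understood under GRH, by a method developed by Serre and refined by Cojocaru and Murty \cite{CojocaruMurty}. Akbary and Ghioca \cite{AkbaryGhioca} treated $\tau(d_1(p))$, and Freiberg and Kurlberg \cite{FreibergKurlberg} treated the exponent $d_2(p)$. Both results are unconditional for CM curves, and the unconditional statements for all curves are recorded as Conjectures 2 and 3 of \cite{Bell}. Felix and Murty \cite{FelixMurty} considered general $f$ satisfying
\begin{equation}\label{E:Growth}
\sum_{d\le y}|g(d)|\ll y^{1+\alpha}.
\end{equation}
For non-CM curves and $\alpha<1/2$, they proved the expected formula under GRH, with error term $O(x^{(5+2\alpha)/6+\varepsilon})$. Akbary and Felix \cite{AkbaryFelix} obtained such formulas on average over $E$.

Conjecture \ref{C:Kowalski} is the case $\alpha=1$, and much less is known about it. For CM curves, Freiberg and Pollack \cite{FreibergPollack} showed that $\sum_{p\le x}d_1(p)\asymp x$. For non-CM curves, Kowalski \cite{Kowalski} obtained the conjectured lower bound under GRH, but no comparable upper bound has been available (see the discussion in \cite[Section 1]{Bell}). The difficulty lies in the large values of $d$ in \eqref{E:Expand}, for which the works above rely on the elementary estimate
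\begin{equation}\label{E:Elementary}
\pi_E(x;d)\ll x^{3/2}/d^3.
\end{equation}
Together with the classical Brun--Titchmarsh inequality, this gives $\sum_{p\le x}d_1(p)\ll x^{5/4}$. Together with GRH, it gives $O(x^{7/6+\varepsilon})$. We know of no better bounds in the literature.

Our first result determines the size of Kowalski's sum up to a power of $\log\log x$. For large $x$, let $\cE(x)$ be the set of primes $p\le x$ for which
\begin{equation}\label{E:Exceptional}
d_1(p)=e\ell\quad\text{with}\quad 1\le e\le(\log x)^5,\quad \ell\text{ prime},\quad\frac{x^{1/4}}{(\log x)^4}<\ell\le x^{1/4}\log x.
\end{equation}
We will see that $\cE(x)$ has $O(x^{3/4}(\log x)^4)$ elements.

\begin{theorem}\label{T:Main}
Let $E/\Q$ be a non-CM elliptic curve, and assume GRH for the Dedekind zeta functions of its division fields.
\begin{enumerate}
\item We have
\[
\sum_{p\le x}d_1(p)\ll\frac{x(\log\log x)^2}{\log x}.
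\]
\item We have
\[
\sum_{\substack{p\le x\\ p\notin\cE(x)}}d_1(p)=C_E\li(x)+O\left(\frac{x}{(\log x)^{3/2}}\right).
\]
\item If $f(k)=o\big(k/(\log\log k)^2\big)$ as $k\to\infty$, then $\sum_{p\le x}f(d_1(p))=(C_E(f)+o(1))\li(x)$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{C:Kowalski} itself. The bound in (1) exceeds the conjectured size by the factor $(\log\log x)^2$, and all of this loss comes from $\cE(x)$. Section \ref{S:Examples} describes what is missing.
\end{remark}

Below the exponent $\alpha=1$, we need no hypothesis at all.

\begin{theorem}\label{T:Uncond}
Let $E/\Q$ be an elliptic curve.
\begin{enumerate}
\item We have $\sum_{p\le x}d_1(p)\ll x\log x$.
\item If $f$ satisfies \eqref{E:Growth} for some $0\le\alpha<1$, then the series \eqref{E:Const} converges absolutely and
\[
\sum_{p\le x}f(d_1(p))=(C_E(f)+o(1))\li(x).
\]
\item Under GRH, the error term in \textup{(2)} is $O(x^{(3+\alpha)/4}\log x)$.
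\end{enumerate}
\end{theorem}

For non-CM curves, this doubles the range of Felix and Murty and removes their use of GRH. In particular, it settles the two conjectures mentioned above.

\begin{corollary}\label{C:Moments}
Let $E/\Q$ be an elliptic curve and let $0<\alpha<1$. Unconditionally, as $x\to\infty$,
\begin{align*}
\frac1{\li(x)}\sum_{p\le x}d_1(p)^\alpha&\longrightarrow\sum_{d\ge1}\frac{d^\alpha}{n_d}\prod_{\ell\mid d}(1-\ell^{-\alpha}),\\
\frac1{\li(x)}\sum_{p\le x}\tau(d_1(p))&\longrightarrow\sum_{d\ge1}\frac1{n_d},\\
\frac1{\li(x^2)}\sum_{p\le x}d_2(p)&\longrightarrow\sum_{d\ge1}\frac1{d\,n_d}\prod_{\ell\mid d}(1-\ell).
\end{align*}
\end{corollary}

Both theorems depend on the following substitute for the Brun--Titchmarsh inequality, which is stronger than \eqref{E:Elementary} throughout the range $d\le\sqrt x$.

\begin{theorem}\label{T:BT}
Let $E/\Q$ be an elliptic curve. Uniformly for $d\ge1$ and $x\ge2$,
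\[
\pi_E(x;d)\ll\frac{x\log(2d)}{d^2\log x}.
\]
\end{theorem}

The idea of the proof is easiest to see for the multiplicative group. If $p\equiv1\pmod d$, then the series $(1+t)^{-1/d}$ agrees modulo $(p,t^p)$ with the polynomial $(1+t)^{(p-1)/d}$, whose degree is much smaller than $p$. Hence many such primes divide a single binomial coefficient. Divisibility of this kind underlies the elementary work of Erd\H{o}s \cite{Erdos} on primes in progressions. On an elliptic curve, if $d\mid d_1(p)$, then division by $d$ in the formal group agrees modulo $p$, to high order, with a rational function of degree about $p/d^2$. We turn this into divisibility of one nonzero integer by means of a Pad\'e approximant. The use of Pad\'e approximation on formal groups of elliptic curves is due to Chudnovsky and Chudnovsky \cite{Chudnovsky} (see also Bost \cite{Bost}). The step in which an auxiliary polynomial has more zeros modulo $p$ than its degree allows is in the spirit of Stepanov's method \cite{Stepanov}.

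Theorem \ref{T:BT} does not distinguish CM from non-CM curves, so it cannot suffice for Theorem \ref{T:Main}. We need two further steps. The values $d_1(p)$ well above $x^{1/4}$ are removed using the size of Hilbert class polynomials. This adapts an argument that goes back to Schoof \cite{Schoof} for exponents and to Elkies \cite{Elkies} for supersingular primes. Near $x^{1/4}$, we use GRH to discard every value of $d_1(p)$ that is not a small multiple of a prime. The sparseness of the primes then saves the last factor of $\log x$.

\begin{remark}
Zero-free half-planes $\operatorname{Re}s>\theta$ for all Dedekind zeta functions were announced in 2026; see \cite{Liu}, and see \cite{FSW} for the resulting form of the Chebotarev density theorem. In combination with \eqref{E:Elementary}, such a result handles even the case $\alpha=0$ only when $\theta<3/4$, and we know of no half-plane that wide. We make no use of these results.
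\end{remark}

We proceed as follows. Section \ref{S:Prelims} collects the standard facts that we need. Section \ref{S:Division} studies division by $d$ in the formal group. Section \ref{S:Counting} contains the proof of Theorem \ref{T:BT} and the bound for large values of $d_1(p)$. We prove Theorem \ref{T:Uncond} and Corollary \ref{C:Moments} in Section \ref{S:Moments}, and Theorem \ref{T:Main} in Section \ref{S:Average}. Section \ref{S:Examples} gives an example and discusses the remaining range.

\section{Preliminaries}\label{S:Prelims}

Fix a model $E\colon Y^2=X^3+AX+B$ with $A,B\in\Z$ and discriminant $\Delta_E$. From now on, $p$ denotes a prime not dividing $6\Delta_E$, and $E_p$ denotes the reduction of $E$ modulo $p$. Leaving out finitely many primes does not affect the results above. The letter $\ell$ denotes an arbitrary prime. Implied constants may depend on $E$, $f$, $\alpha$ and $\varepsilon$, but never on $d$ or $x$.

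\subsection{Invariant Factors and Frobenius}

Write $\Fr_p$ for the Frobenius endomorphism of $E_p$. The following lemma is well known; see \cite[Section 2.2]{Kowalski}.

\begin{lemma}\label{L:Frob}
We have $d\mid d_1(p)$ if and only if $p\nmid d$ and $p$ splits completely in $\Q(E[d])$. In this case, there is an endomorphism $\beta\notin\Z$ of $E_p$, defined over $\F_p$, such that
\[
\Fr_p-1=\beta\circ[d]\qquad\text{and}\qquad\deg\beta=\frac{\#E(\F_p)}{d^2}\le\frac{4p}{d^2}.
\]
\end{lemma}

\begin{proof}
The $p$-torsion of $E_p(\overline{\F}_p)$ is cyclic. Hence $E(\F_p)$ contains a copy of $(\Z/d\Z)^2$ if and only if $p\nmid d$ and $E_p[d]\subseteq E(\F_p)$. For $p\nmid d$, the prime $p$ is unramified in $\Q(E[d])$, and reduction identifies $E[d]$ with $E_p[d]$ compatibly with Frobenius. This proves the first claim.

If $d\mid d_1(p)$, then $[d]$ is separable and its kernel lies in that of $\Fr_p-1$. By \cite[Corollary III.4.11]{Silverman}, there is a unique $\beta$ with $\Fr_p-1=\beta\circ[d]$, and uniqueness shows that $\beta$ is defined over $\F_p$. Its degree is as stated because $\deg(\Fr_p-1)=\#E(\F_p)\le(\sqrt p+1)^2\le4p$. Finally, if $\beta$ were an integer, then $\Fr_p$ would be an integer, and its degree $p$ would be a square.
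\end{proof}

In particular, $\pi_E(x;d)=0$ when $d>2\sqrt x$.

\subsection{Division Fields}

For fixed $d$, Lemma \ref{L:Frob} and the Chebotarev density theorem give
\begin{equation}\label{E:Cheb}
\pi_E(x;d)\sim\li(x)/n_d\qquad(x\to\infty).
\end{equation}
Under GRH for the Dedekind zeta function of $\Q(E[d])$, the effective version of Lagarias--Odlyzko and Serre \cite[Th\'eor\`eme 4]{Serre81} gives
\begin{equation}\label{E:GRH}
\pi_E(x;d)=\frac{\li(x)}{n_d}+O(\sqrt x\log x)\qquad(1\le d\le2\sqrt x);
\end{equation}
see \cite[Proposition 3.6]{Kowalski}. If $E$ is non-CM, then the image of Galois has bounded index in $\GL_2(\Z/d\Z)$ by Serre's open image theorem \cite{Serre72}. Therefore
\begin{equation}\label{E:Degree}
n_d\gg d^{4-\varepsilon}.
\end{equation}

\subsection{The Formal Group}\label{S:Formal}

We refer to \cite[Chapter IV]{Silverman} for this material. The function $t=-X/Y$ is a local parameter at the origin. In terms of $t$, the group law is a series $\mathcal F(t_1,t_2)\in\Z[[t_1,t_2]]$ with $\mathcal F(0,t)=t$, negation is $t\mapsto-t$, and multiplication by $d$ is an odd series $dt+\cdots\in\Z[[t]]$. The function
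\[
u\coloneqq1/X=t^2+\cdots
\]
is an even series with integer coefficients, so $\Z[[t^2]]=\Z[[u]]$. Reducing these series modulo $p$ gives the corresponding series for $E_p$.

Let $\beta$ be a nonzero endomorphism of $E$ or of $E_p$, defined over the ground field. Since $\beta$ commutes with negation, $u\circ\beta=R_\beta(u)$ for a rational function $R_\beta$ over that field. It has degree $\deg\beta$ and satisfies $R_\beta(0)=0$. For the endomorphism $[d]$ of $E$, we call this function $U_d$. Thus $U_d\in\Q(u)$ has degree $d^2$, and its expansion at $0$ satisfies
\begin{equation}\label{E:Ud}
U_d(u)\in d^2u+u^2\Z[[u]].
\end{equation}
The reduction of this series modulo $p$ is the expansion of $u\circ[d]$ on $E_p$.

\subsection{Singular Moduli}\label{S:Singular}

For a negative discriminant $-\Delta$, the Hilbert class polynomial $H_{-\Delta}\in\Z[J]$ is monic, and its roots are the $j$-invariants of the complex elliptic curves whose endomorphism ring has discriminant $-\Delta$. Explicitly,
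\[
H_{-\Delta}(J)=\prod_{(a,b,c)}\big(J-j(\tau_{a,b,c})\big),\qquad\tau_{a,b,c}=\frac{-b+i\sqrt\Delta}{2a},
\]
where $(a,b,c)$ runs over the primitive reduced positive definite forms with $4ac-b^2=\Delta$; see \cite[Section 13]{Cox}. These forms satisfy $|b|\le a\le c$, and the points $\tau=\tau_{a,b,c}$ lie in the standard fundamental domain. There we have $\Im\tau\ge\sqrt3/2$ and $|j(\tau)|\ll e^{2\pi\Im\tau}$.

\begin{theorem}[Deuring; see {\cite[Chapter 13, Theorem 14]{Lang}}]\label{T:Deuring}
Let $E_0$ be an elliptic curve over $\overline{\F}_p$ with an endomorphism $\beta\notin\Z$. There is an elliptic curve $\widetilde E$ over a number field, with an endomorphism $\widetilde\beta$ and a prime $\mathfrak P\mid p$ of good reduction, such that $(\widetilde E,\widetilde\beta)$ reduces modulo $\mathfrak P$ to a pair isomorphic to $(E_0,\beta)$.
\end{theorem}

\subsection{Siegel's Lemma}

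We use the lemma in its simplest form.

\begin{lemma}[{\cite[Lemma 2.9.1]{BombieriGubler}}]\label{L:Siegel}
Consider $r$ homogeneous linear equations in $s>r$ unknowns, with integer coefficients of absolute value at most $K\ge1$. There is a nonzero integer solution whose entries have absolute value at most $(sK)^{r/(s-r)}$.
\end{lemma}

\section{Division in the Formal Group}\label{S:Division}

This section concerns the compositional inverse of $U_d$, which we denote by
\[
V_d(v)=\sum_{k\ge1}c_kv^k\in\Q[[v]],\qquad c_1=d^{-2}.
\]
We show that $V_d$ is poorly approximated by rational functions over $\Q$, but very well approximated modulo each prime $p$ with $d\mid d_1(p)$. Put $q(u)\coloneqq u+Au^3+Bu^4$, and write $\ord$ for the order of vanishing at $v=0$.

\begin{lemma}\label{L:Coeffs}
There is a constant $0<\rho\le1$, depending only on $E$, such that the following hold for all $d,k\ge1$.
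\begin{enumerate}
\item $d^{4k}c_k\in\Z$.
\item $|c_k|\le\rho^{-k}$.
\item $d^2q(v)V_d'(v)^2=q(V_d(v))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:Ud}, the series $d^{-4}U_d(d^2u)$ lies in $u+u^2\Z[[u]]$, so its inverse has integer coefficients. That inverse is $d^{-2}V_d(d^4v)$, which proves (1).

Let $\wp$ be the Weierstrass function for which $z\mapsto(\wp(z),\wp'(z)/2)$ parametrizes $E(\mathbb C)$. Near $0$, we may write $1/\wp(z)=W(z^2)$, where $W(s)=s+\cdots$ is holomorphic. The definition of $U_d$ gives $U_d(W(s))=W(d^2s)$, and hence
\begin{equation}\label{E:VW}
V_d(v)=W\big(W^{-1}(v)/d^2\big).
\end{equation}
Choose a closed disc $\mathcal D$ centered at $0$ on which $W$ is holomorphic and $|W|\le1$. Then choose $\rho\le1$ such that $W^{-1}$ is holomorphic on $|v|\le\rho$ and takes values in $\mathcal D$ there. By \eqref{E:VW}, the function $V_d$ is holomorphic and bounded by $1$ on $|v|\le\rho$ for every $d$. Cauchy's estimate gives (2).

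Finally, the function $w(z)=1/\wp(z)$ satisfies $w'^2=4q(w)$, and $V_d(w(z))=w(z/d)$. Differentiating the last identity and squaring gives (3).
\end{proof}

The differential equation yields a zero estimate that is uniform in $d$.

\begin{lemma}\label{L:Zero}
Let $d\ge2$ and $n\ge1$. If $P_0,P_1\in\Q[v]$ have degree at most $n$ and are not both zero, then $P_0+P_1V_d\neq0$ and
\[
\ord(P_0+P_1V_d)\le4n+2.
\]
\end{lemma}

\begin{proof}
The claim is clear if $P_1=0$, so assume that $P_1\ne0$ and put $r=-P_0/P_1$. We have $r\ne V_d$, since otherwise $r(U_d(u))=u$ and comparing degrees would give $d^2\deg r=1$. Let $k=\ord(r-V_d)$, so that
\[
\ord(P_0+P_1V_d)=\ord P_1+k.
\]
If $k\le1$, then this is at most $n+1$. Suppose that $k\ge2$, and write $r=V_d+\eta$ with $\eta=cv^k+\cdots$ and $c\ne0$. By Lemma \ref{L:Coeffs}(3),
\[
\Phi\coloneqq d^2q(v)r'^2-q(r)=d^2q(v)\big(2V_d'\eta'+\eta'^2\big)-\big(q(V_d+\eta)-q(V_d)\big).
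\]
Since $q(v)=v+O(v^3)$, $V_d'(0)=d^{-2}$ and $2k-1>k$, the first term on the right is $2kcv^k+O(v^{k+1})$. The second is $cv^k+O(v^{k+1})$. Thus $\Phi=(2k-1)cv^k+\cdots$ is nonzero of order $k$. On the other hand,
\[
P_1^4\Phi=d^2q(v)(P_0'P_1-P_0P_1')^2+P_0P_1^3+AP_0^3P_1-BP_0^4
\]
is a polynomial of degree at most $4n+2$. It follows that $4\ord P_1+k\le4n+2$, which proves the lemma.
\end{proof}

We now pass to characteristic $p$. If $p\nmid d$, then Lemma \ref{L:Coeffs}(1) allows us to reduce $V_d$ modulo $p$. We indicate reduction by a bar.

\begin{lemma}\label{L:Congruence}
Suppose that $d\mid d_1(p)$. There are polynomials $Q_0,Q_1\in\F_p[v]$ of degree at most $\#E(\F_p)/d^2$, with $Q_1(0)\ne0$, such that
\[
Q_1\overline V_d\equiv Q_0\pmod{v^{(p+1)/2}}.
\]
\end{lemma}

\begin{proof}
Let $\beta$ be as in Lemma \ref{L:Frob}, and write $R_\beta=Q_0/Q_1$ in lowest terms. These polynomials have degree at most $\deg\beta$, and $Q_1(0)\ne0$ because $R_\beta(0)=0$. The relation $\Fr_p-1=\beta\circ[d]$ gives
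\[
R_\beta(\overline U_d(u))=u\circ(\Fr_p-1).
\]
Since $t\circ\Fr_p=t^p$, we have
\[
t\circ(\Fr_p-1)=\overline{\mathcal F}(t^p,-t)\equiv-t\pmod{t^p}.
\]
As $u=t^2+\cdots$ is even in $t$, this implies that $u\circ(\Fr_p-1)\equiv u\pmod{t^{p+1}}$. Therefore
\[
R_\beta(\overline U_d(u))\equiv u\pmod{u^{(p+1)/2}}.
\]
Substituting $u=\overline V_d(v)$ gives $R_\beta(v)\equiv\overline V_d(v)\pmod{v^{(p+1)/2}}$, as required.
\end{proof}

\section{Counting Split Primes}\label{S:Counting}

Here we prove two unconditional upper bounds. In each case, we construct a nonzero integer of controlled size that is divisible by all the primes being counted.

\begin{proposition}\label{P:Dyadic}
For all $d\ge1$ and $y\ge2$,
\[
\sum_{\substack{y/2<p\le y\\ d\mid d_1(p)}}\log p\ll\frac{y\log(2d)}{d^2}.
\]
\end{proposition}

\begin{proof}
For $d\le16$, this follows from Chebyshev's estimate, so assume that $d\ge17$. Put $M=\lfloor4y/d^2\rfloor$. By Lemma \ref{L:Frob}, the sum is empty unless $M\ge1$, which we also assume.

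We look for $P_0,P_1\in\Z[v]$ of degree at most $4M$, not both zero, such that
\begin{equation}\label{E:Pade}
P_0+P_1V_d\equiv0\pmod{v^{6M}}.
\end{equation}
This is a system of $6M$ linear equations in $8M+2$ unknowns. Multiply the equation for the coefficient of $v^k$ by $d^{4k}$. By Lemma \ref{L:Coeffs}, the system then has integer coefficients of absolute value at most $(d^4/\rho)^{6M}$. Lemma \ref{L:Siegel} provides a solution whose coefficients are bounded by
\[
H\coloneqq\big((8M+2)(d^4/\rho)^{6M}\big)^3.
\]
Note that $\log H\ll M\log d$.

Let $N=\ord(P_0+P_1V_d)$. By \eqref{E:Pade} and Lemma \ref{L:Zero},
\[
6M\le N\le16M+2\le18M.
\]
Let $\gamma\ne0$ be the coefficient of $v^N$ in $P_0+P_1V_d$. Since $N>4M$, the polynomial $P_0$ does not contribute to $\gamma$. By Lemma \ref{L:Coeffs}, the number $\Gamma\coloneqq d^{4N}\gamma$ is a nonzero integer, and $|\gamma|\le(4M+1)H\rho^{-N}$. Hence
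\begin{equation}\label{E:Gamma}
\log|\Gamma|\ll M\log d.
\end{equation}

Now let $y/2<p\le y$ with $d\mid d_1(p)$. We claim that $p\mid\Gamma$. Since $d\ge17$,
\begin{equation}\label{E:Room}
N\le18M\le\frac{72y}{d^2}<\frac y4<\frac{p+1}2.
\end{equation}
The polynomials $Q_0,Q_1$ of Lemma \ref{L:Congruence} have degree at most $M$, and
\begin{equation}\label{E:Key}
Q_1\big(\overline P_0+\overline P_1\overline V_d\big)\equiv\overline P_0Q_1+\overline P_1Q_0\pmod{v^{(p+1)/2}}.
\end{equation}
By \eqref{E:Pade}, the left side is divisible by $v^{6M}$. By \eqref{E:Room}, so is the right side. But the right side is a polynomial of degree at most $5M$, so it is zero. Since $Q_1(0)\neq0$, it follows from \eqref{E:Key} that
\[
\overline P_0+\overline P_1\overline V_d\equiv0\pmod{v^{(p+1)/2}}.
\]
Using \eqref{E:Room} again, we find that $\gamma$ reduces to zero modulo $p$. This proves the claim.

The sum in the proposition is therefore at most $\log|\Gamma|$, and \eqref{E:Gamma} completes the proof.
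\end{proof}

\begin{proof}[Proof of Theorem \ref{T:BT}]
By Proposition \ref{P:Dyadic}, the interval $(y/2,y]$ contains $O(y\log(2d)/(d^2\log y))$ primes with $d\mid d_1(p)$. We sum this bound over the values $y=x/2^i\ge2$.
\end{proof}

Since $\pi_E(x;d)=0$ for $d>2\sqrt x$, the theorem implies that
\begin{equation}\label{E:BTsimple}
\pi_E(x;d)\ll x/d^2\qquad\text{for all }d\ge1.
\end{equation}

For non-CM curves, we can also count all the large values of $d_1(p)$ at once. The next bound has the same shape as \eqref{E:Elementary}, but it covers every $d\ge D$ simultaneously.

\begin{proposition}\label{P:Large}
If $E$ is non-CM, then for all $x\ge2$ and $D\ge1$,
\[
\#\{p\le x:d_1(p)\ge D\}\ll\frac{x^{3/2}}{D^3}\qquad\text{and}\qquad\sum_{\substack{p\le x\\ d_1(p)\ge D}}d_1(p)\ll\frac{x^{3/2}}{D^2}.
\]
\end{proposition}

\begin{proof}
We may assume that $D\le2\sqrt x$. Put $Z=16x/D^2\ge4$, and write $j(E)=r/s$ in lowest terms with $s>0$. Define
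\[
\Theta\coloneqq\prod_{\Delta\le Z}s^{\deg H_{-\Delta}}H_{-\Delta}(r/s),
\]
where $-\Delta$ runs over negative discriminants. This is an integer, and it is nonzero because $E$ is non-CM.

Let $p\le x$ with $d_1(p)\ge D$, and let $\beta$ be given by Lemma \ref{L:Frob} for $d=d_1(p)$. The ring $\Z[\beta]$ is an imaginary quadratic order whose discriminant has absolute value at most $4\deg\beta\le Z$. Lift $(E_p,\beta)$ to $(\widetilde E,\widetilde\beta)$ by Theorem \ref{T:Deuring}. The endomorphism ring of $\widetilde E$ contains $\Z[\widetilde\beta]\simeq\Z[\beta]$, so it has discriminant $-\Delta$ for some $\Delta\le Z$. Now $j(\widetilde E)$ is a root of $H_{-\Delta}$, we have $p\nmid s$, and $j(\widetilde E)\equiv r/s\pmod{\mathfrak P}$. Hence $p\mid\Theta$.

By Section \ref{S:Singular},
\[
\log|\Theta|\le\sum_{(a,b,c)}\log\big(|r|+s|j(\tau_{a,b,c})|\big)\ll\sum_{(a,b,c)}\Im\tau_{a,b,c},
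\]
where the sums are over primitive reduced forms with $4ac-b^2\le Z$. These forms satisfy $3ac\le Z$. For each $a\le\sqrt Z$, there are at most $3a$ choices of $b$ and at most $Z/a$ choices of $c$, and $\Im\tau_{a,b,c}\le\sqrt Z/a$. It follows that
\[
\sum_{\substack{p\le x\\ d_1(p)\ge D}}\log p\le\log|\Theta|\ll Z^{3/2}\sum_{a\le\sqrt Z}\frac1a\ll\frac{x^{3/2}\log x}{D^3}.
\]
So $(x/2,x]$ contains $O(x^{3/2}/D^3)$ primes with $d_1(p)\ge D$. Summing over dyadic intervals gives the first bound. The second follows by applying the first to each range $2^iD\le d_1(p)<2^{i+1}D$.
\end{proof}

\section{Unconditional Averages and Moments}\label{S:Moments}

With Theorem \ref{T:BT} in hand, the large values of $d$ in \eqref{E:Expand} can be estimated term by term.

\begin{proof}[Proof of Theorem \ref{T:Uncond}]
By \eqref{E:Expand} and \eqref{E:BTsimple},
\[
\sum_{p\le x}d_1(p)\ll\sum_{d\le2\sqrt x}\varphi(d)\frac{x}{d^2}\ll x\log x,
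\]
which is (1).

Now assume \eqref{E:Growth} with $0\le\alpha<1$. Splitting into dyadic ranges, we obtain
\begin{equation}\label{E:Tail}
\sum_{d>y}\frac{|g(d)|\log(2d)}{d^2}\ll y^{\alpha-1}\log y\qquad(y\ge2).
\end{equation}
Comparing Theorem \ref{T:BT} with \eqref{E:Cheb} shows that $1/n_d\ll\log(2d)/d^2$, so $C_E(f)$ converges absolutely. We apply \eqref{E:Tail} to the terms with $d>y$ in both \eqref{E:Expand} and \eqref{E:Const}. This gives
\begin{equation}\label{E:Split}
\sum_{p\le x}f(d_1(p))-C_E(f)\li(x)=\sum_{d\le y}g(d)\left(\pi_E(x;d)-\frac{\li(x)}{n_d}\right)+O\left(\frac{x\,y^{\alpha-1}\log y}{\log x}\right).
\end{equation}
For fixed $y$, the sum on the right is $o(\li(x))$ by \eqref{E:Cheb}. Letting $x\to\infty$ and then $y\to\infty$ proves (2). Under GRH, that sum is $O(y^{1+\alpha}\sqrt x\log x)$ by \eqref{E:GRH}, and the choice $y=x^{1/4}$ proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Moments}]
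For $f(k)=k^\alpha$, we have $g(d)=d^\alpha\prod_{\ell\mid d}(1-\ell^{-\alpha})$, which lies between $0$ and $d^\alpha$. For $f=\tau$, we have $g=1$. The first two limits thus follow from Theorem \ref{T:Uncond}(2).

For the third, take $f(k)=1/k$. Then $g(d)=d^{-1}\prod_{\ell\mid d}(1-\ell)$, so $|g(d)|\le1$ and
\[
\sum_{p\le x}\frac1{d_1(p)}=(C_E(f)+o(1))\frac{x}{\log x}.
\]
The Hasse bound gives $d_2(p)=p/d_1(p)+O(\sqrt p)$. By partial summation,
\[
\sum_{p\le x}d_2(p)=(C_E(f)+o(1))\frac{x^2}{2\log x},
\]
and $\li(x^2)\sim x^2/(2\log x)$.
\end{proof}

\section{The Average of the First Invariant Factor}\label{S:Average}

We turn to Theorem \ref{T:Main}. For the rest of the section, $E$ is non-CM, $x$ is sufficiently large, and
\[
\cL\coloneqq\log x,\qquad y\coloneqq x^{1/4}\cL^{-4},\qquad z\coloneqq x^{1/4}\cL.
\]
In this notation, $\cE(x)$ consists of the primes $p\le x$ such that $d_1(p)=e\ell$ with $e\le\cL^5=z/y$ and $y<\ell\le z$. Our first lemma does not require GRH.

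\begin{lemma}\label{L:Exceptional}
We have
\[
\#\cE(x)\ll x^{3/4}\cL^4\qquad\text{and}\qquad\sum_{p\in\cE(x)}d_1(p)\ll\frac{x(\log\cL)^2}{\cL}.
\]
\end{lemma}

\begin{proof}
By \eqref{E:BTsimple}, we have $\#\cE(x)\ll\sum_{\ell>y}x/\ell^2\ll x/y$, which is the first bound. Similarly,
\[
\sum_{p\in\cE(x)}d_1(p)\le\sum_{e\le\cL^5}\ \sum_{y<\ell\le z}e\ell\,\pi_E(x;e\ell)\ll x\sum_{e\le\cL^5}\frac1e\sum_{y<\ell\le z}\frac1\ell.
\]
The sum over $e$ is $O(\log\cL)$. By Mertens's theorem, the sum over $\ell$ is
\[
\log\frac{\log z}{\log y}+O\left(\frac1\cL\right)\ll\frac{\log\cL}{\cL}.\qedhere
\]
\end{proof}

All other large values of $d_1(p)$ make a negligible contribution.

\begin{lemma}\label{L:Rest}
Under GRH,
\[
\sum_{\substack{p\le x,\ p\notin\cE(x)\\ d_1(p)>y}}d_1(p)\ll\frac{x}{\cL^2}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{P:Large}, the primes with $d_1(p)>z$ contribute $O(x^{3/2}/z^2)=O(x/\cL^2)$.

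Suppose that $p\le x$, $p\notin\cE(x)$ and $y<d_1(p)\le z$. We claim that $d_1(p)$ has a divisor $\delta$ with
\begin{equation}\label{E:Delta}
x^{1/10}\le\delta\le y.
\end{equation}
Let $\ell$ be the largest prime factor of $d_1(p)$. If $\ell>y$, then $d_1(p)/\ell<z/y$, and so $p\in\cE(x)$. Hence $\ell\le y$. If $\ell\ge x^{1/10}$, we take $\delta=\ell$. Otherwise, we multiply the prime factors of $d_1(p)$ together one at a time, with multiplicity, until the product first reaches $x^{1/10}$. This product is less than $x^{1/5}\le y$, which proves the claim.

By \eqref{E:GRH} and \eqref{E:Degree}, the number of $p\le x$ for which $d_1(p)$ has a divisor satisfying \eqref{E:Delta} is
\[
\ll\sum_{x^{1/10}\le\delta\le y}\left(\frac{x}{\delta^{3.9}}+\sqrt x\,\cL\right)\ll x^{0.71}+x^{3/4}\cL^{-3}\ll x^{3/4}\cL^{-3}.
\]
Each prime under consideration contributes at most $z=x^{1/4}\cL$, so their total is $O(x/\cL^2)$.
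\end{proof}

\begin{proposition}\label{P:Formula}
Assume GRH, and let $f$ be an arithmetic function with $|f(k)|\le k$ for all $k$. Then
\[
\sum_{\substack{p\le x\\ p\notin\cE(x)}}f(d_1(p))=C_E(f)\li(x)+O\left(\frac{x}{\cL^{3/2}}\right).
\]
\end{proposition}

\begin{proof}
By M\"obius inversion, $|g(d)|\le\sigma(d)$, where $\sigma$ is the sum of divisors function. By \eqref{E:Degree}, the series $C_E(f)$ converges absolutely, and its terms with $d>y$ contribute $O(1/y)$. Define
\[
f_y(k)\coloneqq\sum_{d\mid k,\ d\le y}g(d).
\]
Since $\sum_{d\le y}\sigma(d)\ll y^2$, the estimate \eqref{E:GRH} gives
\begin{equation}\label{E:Truncated}
\sum_{p\le x}f_y(d_1(p))=\sum_{d\le y}g(d)\pi_E(x;d)=C_E(f)\li(x)+O\left(\frac xy+y^2\sqrt x\,\cL\right).
\end{equation}
The error term here is $O(x/\cL^7)$.

Suppose that $p\in\cE(x)$, and write $d_1(p)=e\ell$ as in \eqref{E:Exceptional}. The divisors of $e\ell$ that are at most $y$ are exactly the divisors of $e$, so $|f_y(d_1(p))|=|f(e)|\le\cL^5$. By Lemma \ref{L:Exceptional}, removing $\cE(x)$ from the left side of \eqref{E:Truncated} changes it by $O(x^{3/4}\cL^9)$.

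It remains to replace $f_y$ by $f$. The two functions agree for $k\le y$. For $y<k\le2\sqrt x$, we use the inequality $\sigma(d)/d\le\sigma(k)/k$ for $d\mid k$, together with $\sigma(k)\ll k\log\log k$, to get
\[
|f(k)-f_y(k)|\le\sum_{d\mid k}\sigma(d)\le\frac{\sigma(k)^2}{k}\ll k(\log\cL)^2.
\]
By Lemma \ref{L:Rest}, the replacement introduces an error of $O(x(\log\cL)^2/\cL^2)$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
Part (2) is the case $f(k)=k$ of Proposition \ref{P:Formula}. Part (1) follows from (2) and Lemma \ref{L:Exceptional}.

For (3), we may rescale $f$ so that $|f(k)|\le k$ for all $k$. Every $p\in\cE(x)$ satisfies $d_1(p)>y$, and hence $\log\log d_1(p)\gg\log\cL$. Thus $f(d_1(p))=o(d_1(p)/(\log\cL)^2)$ uniformly on $\cE(x)$. By Lemma \ref{L:Exceptional}, these primes contribute $o(x/\cL)$, and Proposition \ref{P:Formula} accounts for the others.
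\end{proof}

\section{An Example and the Remaining Range}\label{S:Examples}

We close with an instance of Lemma \ref{L:Congruence} that can be checked by hand, and with a description of what separates Theorem \ref{T:Main} from Conjecture \ref{C:Kowalski}.

\subsection{An Example of the Congruence}

Solving the differential equation in Lemma \ref{L:Coeffs} term by term gives
\[
V_d(v)=\frac{v}{d^2}+\frac A5\left(\frac1{d^6}-\frac1{d^2}\right)v^3+\frac B7\left(\frac1{d^8}-\frac1{d^2}\right)v^4+O(v^5).
\]

\begin{example}
Let $E$ be the curve $Y^2=X^3+13X+3$. Its $j$-invariant has denominator $9031$, so $E$ is non-CM. The affine points of $E$ over $\F_{13}$ are $(0,\pm4)$, $(1,\pm2)$, $(3,\pm2)$ and $(9,\pm2)$. Their first coordinates are the roots of the $3$-division polynomial $3X(X^3-1)$, so $E(\F_{13})\simeq(\Z/3\Z)^2$.

By Lemma \ref{L:Congruence}, the series $V_3$ agrees modulo $(13,v^7)$ with a rational function of degree at most $1$. As $c_2=0$, this function must be $v/9$, so $c_3,\dots,c_6$ must vanish modulo $13$. In agreement with this,
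\[
V_3(v)=\frac v9-\frac{16\cdot13}{729}\,v^3-\frac{8\cdot13}{2187}\,v^4+O(v^5).
\]
\end{example}

\subsection{The Remaining Range}

By Theorem \ref{T:Main}(2), Conjecture \ref{C:Kowalski} is equivalent under GRH to the estimate
\[
\sum_{p\in\cE(x)}d_1(p)=o\left(\frac{x}{\log x}\right),
\]
which we are unable to prove. The obstacle is already visible for primes $\ell$ between $x^{1/4}$ and $2x^{1/4}$. For these, Theorem \ref{T:BT} gives
\[
\sum_{x^{1/4}<\ell\le2x^{1/4}}\ell\,\pi_E(x;\ell)\ll\frac{x}{\log x}.
\]
This is exactly the size of the conjectured main term, and both \eqref{E:GRH} and Proposition \ref{P:Large} give weaker bounds here. The proof of Lemma \ref{L:Exceptional} shows that a small further saving would be enough. Namely, Conjecture \ref{C:Kowalski} would follow from GRH if \eqref{E:BTsimple} could be improved by a factor of $(\log\log x)^{2+\varepsilon}$ for the integers $d=e\ell$ in \eqref{E:Exceptional}.

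\end{document}
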